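\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cy}{\mathbf c}
\newcommand{\de}{\mathbf d}
\newcommand{\sli}{\mathbf s}
\newcommand{\wt}{\widetilde}

\title{Iterated cycling and sliding of braids: \\ a polynomial bound in length and braid index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Birman, Gebhardt and Gonz\'alez-Meneses asked how many cyclings are needed to move a braid from its super summit set into its ultra summit set, and whether this number is polynomial in the braid index $n$ and the canonical length $\ell$. We prove that it is. There is a polynomial $P$ such that every braid, whatever its Thurston--Nielsen type, lies on a closed orbit after $P(n)\ell^2$ cyclings. The same holds for decycling and for cyclic sliding. The exponent $2$ is optimal, for cycling already in $B_5$ and for sliding in $B_7$, so the linear bound conjectured for sliding is false. As an application, an element of the ultra summit set, an element of a sliding circuit, and a rigid conjugate when there is one, can be computed in time polynomial in both $n$ and $\ell$.
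\end{abstract}

\tableofcontents

\section{Introduction}

The solutions of the conjugacy problem in the braid group $B_n$ that descend from Garside's work \cite{garside} have two stages. A braid $X$ is first conjugated into a finite set which depends only on its conjugacy class, and this set is then explored. For the super summit set $SSS(X)$ of \cite{EM}, the first stage takes a number of steps which is polynomial in $n$ and in the canonical length $\ell$ of $X$ \cite{BKL}. The smaller sets now in use are the ultra summit set $USS(X)$ of Gebhardt \cite{geb} and the set of sliding circuits $SC(X)$ of Gebhardt and Gonz\'alez-Meneses \cite{GG1}. They are reached by iterating an operation, cycling $\cy$ or cyclic sliding $\sli$, until it enters a closed orbit. This must happen because $SSS(X)$ is finite. But $SSS(X)$ can be exponentially large even when $n$ is fixed \cite{caruso}, so finiteness gives no useful estimate.

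To bound the number of cyclings is open question 3 in the program of Birman, Gebhardt and Gonz\'alez-Meneses \cite[\S1.4]{BGGM1}. In \cite[\S5.1]{BGGM2} it is the first of the problems left open for pseudo-Anosov braids. The corresponding question for sliding is the unknown quantity in the complexity estimates of \cite{GG2,GW}, where a bound linear in $\ell$ is conjectured. We answer both questions, for all braids.

\begin{theorem}\label{T:main}
There is a polynomial $P$ with the following property. If $X\in B_n$ has canonical length $\ell\geq 1$ and $m\geq P(n)\ell^2$, then each of $\cy^m(X)$, $\de^m(X)$ and $\sli^m(X)$ lies on a closed orbit of the corresponding operation. In particular $\sli^m(X)\in SC(X)$, and if $X\in SSS(X)$ then $\cy^m(X)\in USS(X)$.
\end{theorem}

\begin{theorem}\label{T:sharp}
For every $k\geq4$ there are braids $Y_k\in B_5$ and $Z_k\in B_7$, lying in their super summit sets and of canonical lengths $k$ and $k+1$, such that $\cy^m(Y_k)\notin USS(Y_k)$ and $\sli^m(Z_k)\notin SC(Z_k)$ for all $m\leq k^2-4k+1$.
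\end{theorem}

Theorem~\ref{T:main} bounds the time needed to enter the closed orbit. The length of that orbit admits no polynomial bound (Example~\ref{E:long}), so the theorem cannot be proved by looking for an early repetition. We have not tried to optimize the degree of $P$.

The closest earlier result known to us is due to Calvez \cite{calvez}. For fixed $n$, a pseudo-Anosov braid with a rigid conjugate reaches one after a number of slidings which is linear in $\ell$. The constant comes from the Masur--Minsky conjugacy bound, and its dependence on $n$ is not controlled. For $B_4$ see also \cite{CW}. The polynomial algorithms for the Thurston--Nielsen classification in \cite{BW,baroni,MSTY} do not use summit sets and give no information about cycling.

Our proof combines several known ideas. That iterated cycling is governed by greatest common divisors of powers goes back to \cite{BGGM1}. We read the supremum of a braid from the Lawrence--Krammer matrix \cite{krammer}, and also from winding numbers of arcs \cite{wiest}, which we express in the language of graded curves \cite{KS}. On the pseudo-Anosov pieces we use Gu\'eritaud's construction \cite{gue} of Agol's veering triangulations. Slopes of saddle connections serve as a clock there, as they do in \cite{MSTY}. The resulting recursion is linear over the max-plus semiring, and we use a standard kind of transience bound for it \cite{HA}. The new step is to assemble these local recursions into an exact identity for the whole braid.

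The paper is organized as follows. In $\S$\ref{S:gcd} we reduce Theorem~\ref{T:main} to a statement about suprema. In $\S$\ref{S:arcs} we interpret suprema as degrees of crossings, and cut the disc along the canonical reduction system. The pseudo-Anosov pieces are studied in $\S$\ref{S:pA}, and the proof is completed in $\S$\ref{S:proof}. The applications, and the proof of Theorem~\ref{T:sharp}, are in $\S$\ref{S:applications}.

\subsection{Definitions and basic facts}

We use the classical Garside structure of $B_n$, with half twist $\Delta$, prefix order $\preccurlyeq$ and greatest common divisor $\wedge$. We assume $n\geq3$, since $B_2$ is abelian. The \emph{infimum} and \emph{supremum} of $X$ are the largest $p$ and the smallest $s$ such that $\Delta^p\preccurlyeq X\preccurlyeq\Delta^s$. The \emph{canonical length} is their difference. The set $SSS(X)$ consists of the conjugates of $X$ of minimal canonical length. We write $X^g=g^{-1}Xg$.

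\begin{definition}
The \emph{initial factor} of $X$ is $\iota(X)=X\Delta^{-\inf X}\wedge\Delta$. The \emph{cycling}, \emph{decycling} and \emph{cyclic sliding} of $X$ are
$$
\cy(X)=X^{\iota(X)},\qquad \de(X)=X^{\iota(X^{-1})\Delta^{-1}},\qquad \sli(X)=X^{\iota(X)\wedge\iota(X^{-1})}.
$$
The set $USS(X)$ is the union of the closed $\cy$-orbits in $SSS(X)$, and $SC(X)$ is the union of the closed $\sli$-orbits in the conjugacy class of $X$.
\end{definition}

These operations commute with conjugation by $\Delta$ and with multiplication by $\Delta^2$. They never decrease the infimum or increase the supremum. We need two further facts.

\begin{theorem}[\cite{BKL,GG1,GG2}]\label{T:SSS}
After $\ell n^2$ cyclings the infimum of $X$ is maximal in its conjugacy class. After $\ell n^2$ slidings $X$ lies in $SSS(X)$.
\end{theorem}

\begin{theorem}[{\cite[\S6]{krammer}}]\label{T:krammer}
Let $\rho$ be the Lawrence--Krammer representation, which has dimension $\nu=n(n-1)/2$ over $\Z[\mathsf q^{\pm1},\mathsf t^{\pm1}]$. Then $\sup(g)$ is the largest exponent of $\mathsf t$ in the matrix $\rho(g)$.
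\end{theorem}

{\bf Notation:} From now on $P(n)$ denotes a polynomial which is independent of all other data, and which will be enlarged finitely many times. We write $a\lesssim b$ for $a\leq b+P(n)\ell$, and $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Iterated cycling as a greatest common divisor}\label{S:gcd}

Let $X$ have canonical length at most $\ell$, where $\ell\geq1$. Multiplying by a central element, we assume that $\inf(X)\in\{-1,0\}$. Then
\begin{equation}\label{E:lip}
|\sup(Xh)-\sup(h)|\leq\ell\qquad\text{for every }h\in B_n.
\end{equation}
Fix at most three pairs of integers $(a_j,b_j)$ with $|a_j|\leq1$ and $|b_j|\leq\ell+1$, and define
$$
F(g)=\bigwedge_j X^{-a_j}\,g\,\Delta^{-b_j}.
$$

\begin{theorem}\label{T:F}
There are an integer $N\geq1$ and a braid $\zeta$ commuting with $X$ such that $F^{m+N}(1)=\zeta^{-1}F^m(1)$ for all $m\geq P(n)\ell^2$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:main}, assuming Theorem~\ref{T:F}]
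By Theorem~\ref{T:SSS} we may suppose that the infimum $p$ is constant along the cycling orbit of $X$. If $\inf(X^g)=p$, then $g\,\iota(X^g)=Xg\Delta^{-p}\wedge g\Delta$. Hence $\cy^m(X)=X^{F^m(1)}$ for the pairs $(-1,p)$ and $(0,-1)$, and Theorem~\ref{T:F} gives $\cy^{m+N}(X)=\cy^m(X)$. For sliding we may suppose that the supremum $s$ is constant as well, and we add the pair $(1,-s)$. Finally, $\de(X)^{-1}$ is the conjugate of $\cy(X^{-1})$ by $\Delta$, so the case of decycling follows from that of cycling.
\end{proof}

We have $\sup(g^{-1}h)\leq k$ if and only if $h\preccurlyeq g\Delta^k$. So $g$ is determined by the function $h\mapsto\sup(g^{-1}h)$, and the function of a gcd is the maximum of the functions. Put $\Psi_m(h)=\sup(F^m(1)^{-1}h)$. Since $F$ preserves gcds,
\begin{equation}\label{E:Psi}
\Psi_m(h)=\max\Big\{\sup\big(X^{\sum m_ja_j}h\big)+\sum m_jb_j\ :\ m_j\geq0,\ \sum m_j=m\Big\}.
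\end{equation}
Theorem~\ref{T:F} is equivalent to the identity $\Psi_{m+N}(h)=\Psi_m(\zeta h)$ for all $h$. Most terms in (\ref{E:Psi}) can be discarded.

\begin{lemma}\label{L:corners}
There are finite sets $O_i\subset\Z^2$, independent of $m$ and $h$, whose elements $(a,b)$ satisfy $|a|\leq4\nu$ and $b\approx0$, such that for $m\geq3\nu$
$$
\Psi_m(h)=\max_i\ \max_{(a,b)\in O_i}\ \big(\sup(X^{ma_i+a}h)+mb_i+b\big).
$$
\end{lemma}

\begin{proof}
Let two of the $m_j$ vary, as $k$ and $m'-k$, and keep the remaining one fixed. By Theorem~\ref{T:krammer}, the corresponding terms of (\ref{E:Psi}) are the $\mathsf t$-degrees of matrices $Q^kM$, $0\leq k\leq m'$, where $Q=\mathsf t^b\rho(X)^a$ for some integers $a,b$. Let $\sum c_rz^r$ be the characteristic polynomial of $Q$, and let $r_0$ be the largest index for which $\deg c_r$ is maximal. If $r_0\leq k\leq m'-\nu+r_0$, the Cayley--Hamilton theorem gives
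$$
Q^kM=-\sum_{r\neq r_0}(c_r/c_{r_0})\,Q^{k+r-r_0}M.
$$
The coefficients have degree $\leq0$ for $r<r_0$, and degree $<0$ for $r>r_0$. So $k$ cannot be the smallest index at which the degree is maximal. That index therefore satisfies $k<\nu$ or $m'-k<\nu$.

Repeating this, we see that the maximum in (\ref{E:Psi}) is attained by a term in which $m_j<\nu$ for all $j$ but one, say $i$. Take $O_i=\{\sum_{j\neq i}m_j(a_j-a_i,\,b_j-b_i): 0\leq m_j<\nu\}$.
\end{proof}

\section{Graded arcs and reduction curves}\label{S:arcs}

\subsection{The supremum as a degree}

Let $\Sigma$ be a round disc with $n$ punctures on its horizontal diameter. The bundle of tangent lines of $\Sigma$ has the infinite cyclic cover $\mathcal L=\Sigma\times\R$, in which $(z,\phi)$ lies over the line at angle $\pi\phi$. A \emph{grading} of an arc is a continuous lift $\phi$ of its tangent line to $\mathcal L$. A braid lifts to $\mathcal L$ in a unique way which is the identity near $\partial\Sigma$, so braids act on graded arcs. We orient the generators so that $\Delta^2$ adds $2$ to the grading of an arc between punctures. A Dehn twist then adds $2$ to the gradings inside its curve, and does not change those outside.

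Let $E$ be the family of the $n-1$ horizontal segments joining consecutive punctures, graded by $0$. Let $R$ be the family of $n-1$ vertical chords of the disc which bisect these segments, graded by $1/2$. Throughout the paper $A$ denotes a family $hE$ with $h\in B_n$.

\begin{definition}
A \emph{crossing} of $A$ and $R$ is a pair of lifts $\wt A,\wt R$ of arcs of these families to the universal cover of $\Sigma$ whose ends are linked. Its \emph{degree} is $\lceil\phi_{\wt A}(z)-\phi_{\wt R}(z)\rceil$, where the lifts have been isotoped to meet transversely in a single point $z$. We write $\delta(A)$ for the largest degree of a crossing of $A$ and $R$.
\end{definition}

The degree is invariant under isotopy. It is the winding number label of \cite{wiest}, read where the curve diagram crosses a chord. The main theorem of that paper therefore says:

\begin{theorem}[\cite{wiest}]\label{T:wiest}
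The largest degree of a crossing of $hE$ and $R$ is $\sup(h)$, and the smallest is $\inf(h)$.
\end{theorem}

\subsection{Pieces}

We refer to \cite{FLP,BLM} for the Thurston--Nielsen theory. Cut $\Sigma$ along the canonical reduction system $\mathcal C$ of $X$, and call the components \emph{pieces}. On each piece $Y$ the first return map of $X$ is of finite order or pseudo-Anosov. Both $A$ and $R$ meet every piece essentially.

If a braid preserves $Y$, its \emph{graded restriction} to $Y$ is the isotopy class of its restriction, with the boundary free to rotate, together with the lift to $\mathcal L|_Y$. We denote the shift of gradings by $b$ as $[b]$. If $Y$ is of finite order, then for some $q\leq n^2$ the graded restriction of $X^q$ is a shift $[qt_Y]$. We call the rational number $t_Y$ the \emph{speed} of $Y$. Two adjacent pieces of finite order have different speeds. Otherwise a power of $X$ would be trivial on their union, and $\mathcal C$ would not be minimal.

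\begin{lemma}\label{L:assemble}
For each piece $Y$, let $b_Y$ be an even integer, and let $k_Y$ be an integer such that $X^{k_Y}$ preserves every curve of $\mathcal C$. Suppose that $k_Y$ and $b_Y$ are constant on $X$-orbits. Then some braid commuting with $X$ has graded restriction $X^{k_Y}|_Y[b_Y]$ on every piece $Y$.
\end{lemma}

\begin{proof}
The ungraded restrictions can be glued to form a braid, which is unique up to twists about $\mathcal C$ and $\partial\Sigma$. Its graded restrictions differ from the prescribed ones by shifts. These are even, since the lift of a braid covers its action on oriented tangent lines. The twist about the outer boundary of $Y$ shifts $Y$ and all pieces inside it by $2$. So there is exactly one way to correct all the shifts. By uniqueness, the resulting braid equals its conjugate by $X$.
\end{proof}

Let $Y$ be a pseudo-Anosov piece. Collapse its boundary curves to points, and give it the singular flat metric defined by the invariant foliations. The \emph{vertices} are the punctures, the collapsed curves and the singularities. There are at most $2n$ of them, and each has $O(n)$ prongs. The arcs of $A\cap Y$ and $R\cap Y$ tighten to chains of graded saddle connections, none of them horizontal or vertical. We use the following standard facts about these chains, which are geodesics in the completed universal cover of $Y$, a CAT(0) space (see for instance \cite{MT}).

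Saddle connections from the same family do not cross. Two geodesics meet in a connected set. If they meet transversely at a regular point, the corresponding lifts form a crossing, which we call \emph{regular}. Suppose that they have four distinct ends. If they are disjoint, there is no crossing. If they share a saddle connection and cross, the degree is within $1$ of the difference of their gradings along it. If they meet in a single vertex, then the existence and the degree of a crossing are determined by their graded germs at that vertex and by the order of these germs.

Consider a germ of $A$ and a germ of $R$ at a vertex $v$. Their \emph{relative height} $\beta$ is the difference of their gradings, compared by parallel transport along less than one turn around $v$. It is defined up to $O(n)$. A simple arc makes at most one turn around a vertex. So the degree of a crossing at $v$ is within $O(n)$ of the relative height of two of its germs.

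Some power $X^q$ with $q\leq P(n)$ fixes $v$ and its prongs. It shifts the gradings of these prongs by an integer $qs_v$, and we call $s_v$ the \emph{speed} of $v$. Since it keeps each germ in its quadrant, applying $X^k$ to $A$, with $k\in q\Z$, changes $\beta$ by $ks_v$ with an error less than $1$.

\subsection{Arcs through a reduction curve}\label{SS:sides}

Orient $\gamma\in\mathcal C$ counterclockwise, and choose a lift $\wt\gamma$ with a grading. Let $\wt A$ and $\wt R$ be lifts which both cross $\wt\gamma$. Put
$$
d=\deg(\wt A,\wt\gamma)-\deg(\wt R,\wt\gamma),
$$
with degrees defined as above. Let $\wt Y$ be one of the two lifted pieces adjacent to $\wt\gamma$, and straighten the arcs of $\wt A$ and $\wt R$ in $\wt Y$. If $Y$ is of finite order, we use orthogeodesics of a fixed hyperbolic metric with geodesic boundary. If $Y$ is pseudo-Anosov, we use flat geodesics, and position along $\wt\gamma$ means angle at the corresponding vertex. Let $o_Y$ be the signed distance along $\wt\gamma$ from the foot of $\wt R$ to the foot of $\wt A$, measured in full turns. Define
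$$
\beta_Y=d+2o_Y.
$$
Translating $\wt A$ by one turn along $\wt\gamma$ lowers $d$ by $2$ and raises $o_Y$ by $1$, so it does not change $\beta_Y$. If $Y$ is pseudo-Anosov, $\beta_Y$ agrees with the relative height up to $O(n)$. The following properties are immediate.

\begin{enumerate}
\item[(S1)] The two lifts cross if and only if the orders of their ends on the two sides of $\wt\gamma$ are opposite. In that case the degree is $d$ or $d+1$, according to which of the two opposite arrangements occurs.
\item[(S2)] If $o_Y\neq0$, the order of the ends on the side of $\wt Y$ is given by the sign of $o_Y$, that is, of $\beta_Y-d$.
\item[(S3)] If the two lifts leave $\wt Y$ through the same lifted curve, then $o_Y=0$, and $d$ has the same value at that curve.
\item[(S4)] Let $s$ be the speed of $Y$ if $Y$ is of finite order, and the speed of the vertex $\gamma$ otherwise. We call $s$ the speed of the \emph{side} $(Y,\gamma)$. For $k$ a multiple of some $q\leq P(n)$, applying $X^k$ to $A$ changes $\beta_Y$ by $ks$, with an error less than $1$.
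\end{enumerate}

\section{Pseudo-Anosov pieces}\label{S:pA}

In this section $Y$ is a pseudo-Anosov piece, $q\leq n$ is its return time, and $f$ is the graded restriction of $X^q$. It stretches the horizontal direction by $\lambda>1$. Let $Y^\circ$ be the complement of the vertices. Until Lemma~\ref{L:heights} has been proved, lifts are taken to the universal cover of $Y^\circ$. There the flat metric trivializes $\mathcal L$, so a graded saddle connection has a constant grading in $\R$, which we call its \emph{phase}. Horizontal lines have integer phase. For a saddle connection $e$ put
$$
\kappa(e)=-\frac{\log|\mathrm{slope}(e)|}{2\log\lambda},\qquad\text{so that }\kappa(fe)=\kappa(e)+1.
$$

\subsection{A Markov property of triangles}

Rescale the two foliations generically. The saddle connections which lie in an immersed square with no vertex in its interior are then the edges of a triangulation $\T$, and each triangle is inscribed in such an empty square \cite[\S2]{gue}. There are fewer than $4n$ triangles and fewer than $6n$ edges. Every triangle has sides of both positive and negative slope, since otherwise one of its vertices would lie inside the square.

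\begin{lemma}\label{L:edges}
Every edge $e$ of $\T$ satisfies $|\kappa(e)|<6n$.
\end{lemma}

\begin{proof}
Let $e$ have width $w$, and let $0\leq k\leq\kappa(e)$. The empty square around $e$ contains a rectangle of width $w$ and height $\lambda^{-2k}w$ which contains $e$. Its image under $f^{-k}$ is a square, so $f^{-k}e$ is an edge of $\T$. These edges are distinct, and hence $\kappa(e)<6n$. The lower bound is symmetric.
\end{proof}

Call a saddle connection \emph{flat} if $\kappa\geq6n$ and \emph{steep} if $\kappa\leq-6n$. A \emph{strand} in a triangle is a component of the intersection of its interior with a saddle connection.

\begin{lemma}\label{L:markov}
A lifted flat saddle connection $e$ and a lifted steep one $r$ cross if and only if they meet the interior of a common lifted triangle.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Suppose first that $e$ and $r$ cross a common edge. Their lines converge on one side of it, and we follow them on that side. If they never cross, they reach a triangle $abc$, entered through $ab$, which they do not leave through the same side. Put $a$ on the left, and measure directions in $(0,\pi)$ from that of $b-a$. Let $\theta_1$ and $\theta_2$ be the directions of the left and right segments. Convergence means that $\theta_1<\theta_2$. The left segment leaves through $ac$ or ends at $c$, and the right one leaves through $bc$ or ends at $c$. Therefore
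$$
0<\arg(c-a)<\theta_1<\theta_2<\arg(c-b).
$$
So the three sides lie in the same one of the two arcs into which the directions of $e$ and $r$ divide the projective line. As $e$ is flatter and $r$ is steeper than every side, the three slopes have the same sign. This is a contradiction.

Now suppose that $e$ and $r$ meet a triangle and cross no common side of it. Let $p$ be the vertex of middle height, and $a$ the vertex of middle horizontal position. Then $p\neq a$, by the condition on signs. Let $b$ be the third vertex. Being flatter than all sides, $e$ crosses $ab$. Similarly $r$ crosses $pb$. So $e$ ends at $p$ or crosses $pa$, while $r$ ends at $a$ or crosses $pa$, and they do not both cross $pa$. In each of the three cases they cross inside the triangle.
\end{proof}

Put $c=12n$. If $j\geq c$, the edges of $f^{-j}\T$ are steep. If a lifted triangle of $f^{-j}\T$ overlaps one of $\T$, then one of its sides meets the interior of the latter. Lemma~\ref{L:markov} therefore gives:
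\begin{equation}\label{E:markov}
\parbox{0.85\textwidth}{\it A flat saddle connection which passes through a lifted triangle of $\T$ passes through every lifted triangle of $f^{-j}\T$ which overlaps it, for $j\geq c$.}
\end{equation}
The same holds for steep saddle connections and $f^{j}\T$.

Let $\Gamma$ be the directed graph whose vertices are the triangles of $\T$, with one arrow from $D$ to $D'$ for each component of the overlap of $D$ and $f^{-c}D'$. Since $f$ is topologically mixing, $\Gamma$ is primitive. By Wielandt's bound, any two vertices are joined by a walk of every length $\geq(4n)^2$.

\begin{lemma}\label{L:twice}
There is an integer $c_1=O(n^3)$, with $c_1>2c$, such that two saddle connections with $\kappa(e)-\kappa(r)\geq c_1$ cross at least twice.
\end{lemma}

\begin{proof}
Applying a power of $f$, assume that $-6n-1<\kappa(r)\leq-6n$. If $f^{-16n^2c}e$ is flat, then $e$ passes through every triangle by (\ref{E:markov}), so it crosses $r$. Thus a gap of order $n^3$ forces one crossing. If the gap is twice as large, $e$ crosses every edge of $\T$. It then has at least two strands in each triangle, and Lemma~\ref{L:markov} gives two crossings with $r$.
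\end{proof}

It follows that $\kappa$ varies by less than $c_1$ on the saddle connections of $A$, and also on those of $R$. Moreover its values on $E$ and on $R$ differ by less than $c_1$, because a segment of $E$ crosses $R$ only once. Replacing $\T$ by some $f^k\T$ and shifting $\kappa$ accordingly, we arrange that
$$
-4c_1\leq\kappa\leq-2c_1\quad\text{on }R.
$$
Then $R$ is steep and crosses every edge of $\T$.

\subsection{Heights}

Grade the horizontal direction on each triangle so that some strand of $R$ in it has phase in $(0,1)$. The \emph{height} of a graded strand is the integer nearest to its phase, measured from this grading. Let $G(A)$ be the largest height of a strand of $A$. If a saddle connection of $A$ is an edge, we count it in both adjacent triangles. The triangles of $f^j\T$ carry the transported gradings. The \emph{weight} of an arrow of $\Gamma$ is the integer by which heights change when we pass from the grading of $D$ to that of $f^{-c}D'$.

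\begin{lemma}\label{L:heights}
\begin{enumerate}
\item[\rm(i)] All strands of $R$ have height $\approx0$. The gradings of adjacent triangles of $\T$ differ by an amount $\approx0$, and so do those of overlapping triangles of $\T$ and $f^j\T$, for $|j|\leq P(n)$.
\item[\rm(ii)] $G(fA)\approx G(A)$, and $G(A)\lesssim\delta(A)$.
\item[\rm(iii)] Every relative height at a vertex of $Y$ is $\lesssim G(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B=f^{8c_1}E$ and $0\leq j\leq c+1$. Then $f^{-j}B$ is flat and crosses every edge. By Theorem~\ref{T:wiest} all its crossings with $R$ have degree $\approx0$. By Lemma~\ref{L:markov}, each of its strands in a triangle gives a crossing with each strand of $R$ in that triangle. Hence all strands of $R$ and of $f^{-j}B$ have height $\approx0$. Since $R$ crosses every edge, the statement on adjacent triangles follows.

Let $j=c$ or $j=c+1$. By (\ref{E:markov}), any two overlapping lifted triangles of $f^j\T$ and $\T$ are both crossed by one lift of a saddle connection of $B$. Its height is $\approx0$ in both, so their gradings differ by an amount $\approx0$. Comparing the gradings at a generic point, we obtain the case $j=1$, and then the case $|j|\leq P(n)$.

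(ii) The first statement follows from (i). If $A$ is flat, its highest strand crosses a strand of $R$, so $G(A)\lesssim\delta(A)$. If $\kappa\leq-6c_1$ on $A$, use instead the triangulation $f^{-5c_1}\T$. With respect to it $A$ is steep, and $R$ is flat and passes through every triangle. By (i) its heights differ from the original ones by an amount $\approx0$. In the remaining case $f^{j}A$ is flat for some $j=O(c_1)$, and we conclude by (\ref{E:lip}).

(iii) One turn around a vertex passes through $O(n)$ triangles, so this follows from (i).
\end{proof}

\begin{definition}
The \emph{speeds} $t_+$ and $t_-$ of $Y$ are the largest and the smallest mean weight of a cycle of $\Gamma$, divided by $qc$.
\end{definition}

They are rational, with denominators at most $P(n)$, and $t_\pm\approx0$ by Lemma~\ref{L:heights}.

\begin{lemma}\label{L:distinct}
One has $t_-<t_+$.
\end{lemma}

\begin{proof}
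Otherwise all walks of length $j$ in $\Gamma$ have the same weight, up to an error independent of $j$. For a graded saddle connection $e$, the number of different heights of $f^{cj}e$ would then be bounded.

The monodromy of the graded horizontal direction is an $f$-invariant homomorphism $\chi:\pi_1(Y^\circ)\to\Z$. On a loop around a vertex with $p$ prongs, other than the outer boundary, it takes the value $\pm(p-2)$. By the Euler--Poincar\'e formula one of these vertices has $p=1$, so $\chi$ is onto. For any $k$, the map $f$ lifts to a pseudo-Anosov map of the connected cover defined by $\chi$ modulo $k$. For large $j$, a lift of $f^{cj}e$ passes through all $k$ lifts of a given triangle. So $f^{cj}e$ has at least $k$ different heights, a contradiction.
\end{proof}

The next lemma is of a well-known type \cite{HA}. We include the short proof.

\begin{lemma}\label{L:walks}
Consider a primitive directed graph with $V$ vertices, integer weights of absolute value at most $K\geq1$, and maximal cycle mean $\mu$. Let $M_j(D,D')$ be the largest weight of a walk of length $j$ from $D$ to $D'$. Then $M_j(D,D')-j\mu=O(V^2K)$ for $j\geq2V^2$. There is $j_0=O(V^4K)$ such that, for $j\geq j_0$, this difference depends only on $D$, $D'$ and the class of $j$ modulo $V!$.
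\end{lemma}

\begin{proof}
Subtract $\mu$ from all weights, and call a simple cycle critical if its weight is now $0$. Every other simple cycle has mean at most $-1/V^2$. A walk decomposes into a simple path and simple cycles, which gives the upper bound. The lower bound is given by a walk which spends all but $O(V^2)$ steps on a critical cycle.

A walk of length $j$ which meets no critical cycle has weight at most $2VK-(j-V)/V^2$. So for $j\geq j_0$ an optimal walk visits a vertex $D_0$ of a critical cycle, say of length $k$. Before and after this visit, delete closed subwalks of length divisible by $k$, for as long as possible. This does not lower the weight, and by the pigeonhole principle it leaves a walk of length less than $2kV$. Inserting copies of the critical cycle at $D_0$, we reach any length $j'\geq j_0$ with $j'\equiv j$ modulo $V!$, with no further change of weight. Exchanging $j$ and $j'$ gives equality.
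\end{proof}

\subsection{The profile of a family of arcs}

Let $\tau(A)\in q\Z$ be such that the least value of $\kappa$ on $X^{\tau(A)}A$ lies in $[0,1)$. Then $\tau(X^kA)=\tau(A)-k$ for $k\in q\Z$. Put
$$
H=G(X^{\tau(A)}A),\qquad L_\pm=H-t_\pm\tau(A).
$$
Let $\varrho(A)$ be the largest degree of a regular crossing in $Y$.

\begin{proposition}\label{P:profile}
\begin{enumerate}
\item[\rm(a)] $L_\pm+t_\pm k\lesssim\delta(X^kA)$ for every $k\in\Z$.
\item[\rm(b)] The speed $s_v$ of a vertex lies in $[t_-,t_+]$, and every relative height at $v$ is $\lesssim H-s_v\tau(A)$.
\item[\rm(c)] If a crossing has four distinct ends in a lift of $Y$, its degree is $\lesssim\max(L_+,L_-)$.
\item[\rm(d)] There are $T_0\leq P(n)\ell$ and $\sigma\geq1$, independent of $A$, with the following property. If $k\in\sigma\Z$ and both $\tau(A)$ and $\tau(X^kA)$ are $\leq-T_0$, then all saddle connections of $A$ and $X^kA$ are flatter than all those of $R$, and $\varrho(X^kA)=\varrho(A)+t_+k$. If both are $\geq T_0$, the same holds with `steeper' and $t_-$.
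\end{enumerate}
\end{proposition}

\begin{proof}
For a flat family $A_0$, let $v_D(A_0)\in\Z\cup\{-\infty\}$ be its largest height in the triangle $D$. By (\ref{E:markov}) and its obvious converse,
\begin{equation}\label{E:maxplus}
v_{D'}(f^{cj}A_0)=\max_D\big(v_D(A_0)+M_j(D,D')\big),
\end{equation}
where $M_j$ is computed in $\Gamma$. For steep families and $f^{-c}$ there is the same formula, with the arrows reversed and the weights negated. Together with Lemmas~\ref{L:heights}(ii) and \ref{L:walks}, this gives
\begin{equation}\label{E:V}
G(X^kA)\approx H+\max_\pm\, t_\pm\,(k-\tau(A))\qquad(k\in q\Z).
\end{equation}
Now (a) follows from Lemma~\ref{L:heights}(ii) and (\ref{E:lip}).

Let $\beta$ be a relative height at $v$. For $k$ a multiple of the period of $v$ and its prongs, Lemma~\ref{L:heights}(iii) gives $\beta+s_vk\lesssim G(X^kA)$. Letting $k\to\pm\infty$ in (\ref{E:V}) shows that $s_v\in[t_-,t_+]$. Taking $k$ within $P(n)$ of $\tau(A)$ gives the rest of (b).

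In (c), the two geodesics meet at a regular point, along a saddle connection, or at a vertex. In each case the degree is $\lesssim G(A)$ by Lemma~\ref{L:heights}, and $G(A)\approx\max(L_+,L_-)$ by (\ref{E:V}).

For (d), suppose that $\tau(A)\leq-T_0$. Write $A=f^{cj}A_0$, with $A_0$ flat and $j$ as large as possible. If $T_0$ is a large enough multiple of $qcj_0$, then $j\geq j_0$. A flat strand of height $a$ and a steep strand with phase in $(b,b+1)$ cross with degree $a-b$. So, by Lemma~\ref{L:markov},
$$
\varrho(A)=\max_{D'}\,\big(v_{D'}(A)-r_{D'}\big),
$$
where $r_{D'}$ is the least integer part of a phase of $R$ in $D'$. The same formula holds for $X^kA$, with the same $A_0$, when $qc$ divides $k$. The claim follows from (\ref{E:maxplus}) and Lemma~\ref{L:walks}, with $\sigma=qc\,(4n)!$. The second case is symmetric. One uses $f^{-5c_1}\T$ in place of $\T$, and exchanges the roles of the nearest integer and the integer part.
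\end{proof}

By (d), the speeds $t_\pm$ are growth rates of degrees of crossings. They are therefore independent of our choices, and equal for pieces in the same $X$-orbit.

\section{Proof of the main theorem}\label{S:proof}

We first extend the lower bound for $\delta$ to the sides of pieces of finite order.

\begin{lemma}\label{L:side}
For every side $(Y,\gamma)$ and all lifts $\wt A,\wt R$ through $\wt\gamma$, one has $\beta_Y\lesssim\delta(A)$.
\end{lemma}

\begin{proof}
If $Y$ is pseudo-Anosov, use Lemma~\ref{L:heights}. Let $Y$ be of finite order, and let $Y'$ be the piece on the other side of $\gamma$.

If $|\beta_Y-\beta_{Y'}|>2$, translate $\wt A$ along $\wt\gamma$ until $d$ lies strictly between these two numbers and within $2$ of the larger. By (S1) and (S2) the lifts now cross, so $\delta(A)\geq\beta_Y-2$.

Suppose that $|\beta_Y-\beta_{Y'}|\leq2$. If $Y'$ is pseudo-Anosov, then $\beta_{Y'}\lesssim\delta(A)$ and we are done. Otherwise $t_Y\neq t_{Y'}$. Choose a common multiple $k$ of the periods in (S4) such that $|k|\leq P(n)$, $|k(t_Y-t_{Y'})|>6$ and $kt_Y\geq0$. The previous case applies to $X^kA$ and gives $\beta_Y\lesssim\delta(X^kA)$. We conclude by (\ref{E:lip}).
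\end{proof}

\subsection{The element $\zeta$}

Consider the convex function $w(t)=\max_j(a_jt+b_j)$. To each piece we attach an affine function $w_Y(t)=\alpha_Yt+\eta_Y$. If $Y$ is of finite order, $w_Y$ is the constant $w(t_Y)$. If $Y$ is pseudo-Anosov, $w_Y$ agrees with $w$ at $t_-$ and $t_+$; this makes sense by Lemma~\ref{L:distinct}.

Choose an even $N\geq1$ such that all the numbers $N\eta_Y$ are even integers, and such that $N$ and all $N\alpha_Y$ are multiples of all the periods introduced so far, including the numbers $\sigma$. By Lemma~\ref{L:assemble} there is a braid $\zeta$, commuting with $X$, whose graded restrictions are $X^{N\alpha_Y}|_Y[N\eta_Y]$. The size of $N$ will play no role in the estimates.

Fix an index $i$, and put
$$
u=X^{Na_i}\Delta^{Nb_i}\zeta^{-1},\qquad \omega(t)=w(t)-a_it-b_i,\qquad \omega_Y(t)=w_Y(t)-a_it-b_i.
$$
Then $\omega\geq0$, and $\omega_Y(s)\geq0$ for the speed $s$ of every side or vertex of $Y$. Applying $u^{\pm1}$ to $A$ changes $\beta$ at such a side or vertex by $\mp N\omega_Y(s)$, with an error less than $1$. Call $Y$ \emph{neutral} if $\omega(t_Y)=0$ (finite order case) or $\omega(t_+)=\omega(t_-)=0$ (pseudo-Anosov case). On a neutral piece the graded restriction of $u$ is trivial.

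All speeds have denominators at most $P(n)$, and $t_+-t_-\leq P(n)\ell$. Therefore
\begin{equation}\label{E:gap}
\parbox{0.85\textwidth}{\it each of the numbers $\omega(t_\pm)$, $\omega_Y(s)$ and $|a_i-\alpha_Y|$ is either $0$ or at least $1/(P(n)\ell)$.}
\end{equation}

\begin{proposition}\label{P:transfer}
Let $m_0,m_1\geq P(n)\ell^2$ with $m_1-m_0=\varepsilon N$, where $\varepsilon=\pm1$. Suppose that
\begin{equation}\label{E:dominant}
\delta(X^{m_0(a_j-a_i)}A)+m_0(b_j-b_i)\lesssim\delta(A)\qquad\text{for all }j.
\end{equation}
Then $\delta(u^\varepsilon A)\geq\delta(A)$.
\end{proposition}

Here the polynomial bounding $m_0$ and $m_1$ is chosen after all the polynomials hidden in the symbol $\lesssim$. By (\ref{E:gap}), the product of $m_0$ or $m_1$ with any nonzero number in that list then exceeds every error term.

\begin{proof}
Put $M=\delta(A)$.

\medskip\noindent{\it Step 1. For every side or vertex of a piece $Y$, of speed $s$, all the corresponding values of $\beta$ satisfy}
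\begin{equation}\label{E:loss}
\beta\lesssim M-m_0\,\omega_Y(s).
\end{equation}
Let $Y$ be of finite order. Choose $j$ with $w(t_Y)=a_jt_Y+b_j$. Let $k$ be a multiple of the period of $Y$, within $P(n)$ of $m_0(a_j-a_i)$, and such that $kt_Y\geq m_0(a_j-a_i)t_Y$. Lemma~\ref{L:side} gives $\beta+kt_Y\lesssim\delta(X^kA)$. Now (\ref{E:lip}) and (\ref{E:dominant}) give (\ref{E:loss}). The same argument applies to the degree of a crossing with four distinct ends in a lift of $Y$, since $X^k$ carries it to a crossing whose degree is larger by $kt_Y$.

Let $Y$ be pseudo-Anosov. Proposition~\ref{P:profile}(a) and (\ref{E:dominant}) give
\begin{equation}\label{E:Lpm}
L_\pm\lesssim M-m_0\,\omega(t_\pm).
\end{equation}
Write $s$ as a convex combination of $t_+$ and $t_-$. Then $H-s\tau(A)$ is the same combination of $L_+$ and $L_-$, and $\omega_Y(s)$ is the same combination of $\omega(t_+)$ and $\omega(t_-)$. So (\ref{E:loss}) follows from Proposition~\ref{P:profile}(b).

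\medskip\noindent{\it Step 2. Let $Y$ be pseudo-Anosov and not neutral, and suppose that $M\lesssim\max(L_+,L_-)$. Then $\varrho(u^\varepsilon A)=\varrho(A)$. Moreover the saddle connections of $A$ and $u^\varepsilon A$ are either all flatter or all steeper than those of $R$.}

Suppose that $M\lesssim L_+$, the other case being symmetric. By (\ref{E:Lpm}) and (\ref{E:gap}) we have $\omega(t_+)=0$. Hence $\omega(t_-)>0$, and
$$
\alpha:=a_i-\alpha_Y=\frac{\omega(t_-)}{t_+-t_-}>0.
$$
The graded restriction of $u$ is $X^{N\alpha}|_Y[-N\alpha t_+]$. By (\ref{E:Lpm}) again,
$$
m_0\,\omega(t_-)\lesssim L_+-L_-=-(t_+-t_-)\,\tau(A).
$$
As $t_+-t_-\geq1/P(n)$, this gives $\tau(A)\lesssim-m_0\alpha$. It follows that $\tau(u^\varepsilon A)=\tau(A)-\varepsilon N\alpha\lesssim-m_1\alpha$. By (\ref{E:gap}) both numbers are at most $-T_0$, and Proposition~\ref{P:profile}(d) proves the claim.

\medskip
Now fix a crossing $(\wt A,\wt R)$ of degree $M$. We will find a crossing of $u^\varepsilon A$ and $R$ of the same degree.

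\medskip\noindent{\it Step 3. The two lifts cross no common lift of a curve of $\mathcal C$.}

They then meet a single common lifted piece $\wt Y$, in which they have four distinct ends. If $Y$ is neutral, take the lift of $u^\varepsilon$ which is the identity on $\wt Y$. It carries $\wt A$ to a lift which crosses $\wt R$ with the same degree. If $Y$ is of finite order, Step 1 gives $M\lesssim M-m_0\,\omega(t_Y)$, so $Y$ is neutral.

Let $Y$ be pseudo-Anosov and not neutral. By Proposition~\ref{P:profile}(c), Step 2 applies, so the two geodesics share no saddle connection. If the crossing is regular, then $\varrho(u^\varepsilon A)=\varrho(A)=M$ and we are done. Otherwise the geodesics meet in a single vertex $v$, and two of their germs have relative height $\approx M$. By (\ref{E:loss}) we have $\omega_Y(s_v)=0$. Hence the lift of $u^\varepsilon$ which fixes this vertex and its prongs also preserves their gradings. It keeps each germ of $\wt A$ in its quadrant. By Step 2, each germ also stays on the same side of every germ of $\wt R$. So the crossing persists, with the same degree.

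\medskip\noindent{\it Step 4. The two lifts cross a common lift $\wt\gamma$ of a curve of $\mathcal C$.}

Then $d\in\{M-1,M\}$. The braid $u^\varepsilon$ preserves the oriented curve $\gamma$, so any of its lifts which preserves $\wt\gamma$ shifts the grading of $\wt\gamma$ by an even integer. Composing with a translation along $\wt\gamma$, we get a lift $\wt u$ which preserves this grading. The value of $d$ is then the same for $\wt u\wt A$ as for $\wt A$. By (S1), it suffices to prove that on each side of $\wt\gamma$ the order of the ends does not change. Let $\wt Y$ be the adjacent lifted piece on one side, and let $s$ be the speed of that side.

\emph{Suppose that $\omega_Y(s)>0$.} By (\ref{E:loss}), $\beta_Y\lesssim M-m_0\,\omega_Y(s)$. The new value of $\beta_Y$ is $\lesssim M-m_1\,\omega_Y(s)$. Both values are less than $d$, so the order is unchanged by (S2).

\emph{Suppose that $\omega_Y(s)=0$ and $Y$ is not neutral.} Then $Y$ is pseudo-Anosov, $\wt u$ fixes the prongs at $\wt\gamma$, and $\beta_Y$ changes by less than $1$. If $\beta_Y<d-1$, the order is unchanged by (S2). If $\beta_Y\geq d-1$, then $M\lesssim\max(L_+,L_-)$ by Proposition~\ref{P:profile}(b), so Step 2 applies. The germ of $\wt A$ stays in its quadrant and strictly on the same side of the germ of $\wt R$. Thus $o_Y$ is nonzero and keeps its sign.

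\emph{Suppose that $Y$ is neutral.} Then $\wt u$ acts on $\wt Y$ as a translation along $\wt\gamma$, with no shift of gradings. Since it preserves $d$, it is the identity on $\wt Y$. If the two lifts have different ends in $\wt Y$, their order is unchanged. Otherwise they leave $\wt Y$ through a common lifted curve. This curve is preserved by $\wt u$, and by (S3) the number $d$ has the same value there, before and after applying $\wt u$. So we can repeat the argument in the next piece. The process stops, since $\wt A$ meets only finitely many lifted pieces.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:F}]
Let $m\geq P(n)\ell^2$ and $h\in B_n$. We must show that $\Psi_{m+N}(h)=\Psi_m(\zeta h)$. For an index $i$ and $(a,b)\in O_i$, put $A=X^{ma_i+a}\zeta hE$, and let $u$ be the braid defined above for this $i$. Recall that $\Delta^{Nb_i}$ is central. By Theorem~\ref{T:wiest}, the terms of Lemma~\ref{L:corners} indexed by $(i,a,b)$ in $\Psi_m(\zeta h)$ and in $\Psi_{m+N}(h)$ are, respectively,
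$$
\delta(A)+mb_i+b\qquad\text{and}\qquad\delta(uA)+mb_i+b.
$$

Choose $(i,a,b)$ so that the first term equals $\Psi_m(\zeta h)$. It is then at least as large as the term of (\ref{E:Psi}) with $m_j=m$, for every $j$. By (\ref{E:lip}) and the bounds on $(a,b)$, condition (\ref{E:dominant}) holds for $A$ with $m_0=m$. Proposition~\ref{P:transfer} gives $\delta(uA)\geq\delta(A)$, and so $\Psi_{m+N}(h)\geq\Psi_m(\zeta h)$.

Now choose $(i,a,b)$ so that the second term equals $\Psi_{m+N}(h)$. In the same way, (\ref{E:dominant}) holds for $uA$ with $m_0=m+N$. Proposition~\ref{P:transfer} with $\varepsilon=-1$ gives $\delta(A)\geq\delta(uA)$, which is the reverse inequality.
\end{proof}

\section{Applications}\label{S:applications}

\subsection{Finding a summit element in polynomial time}

\begin{corollary}
Given a word in the generators of $B_n$ which represents $X$, one can compute an element of $USS(X)$ and an element of $SC(X)$, together with conjugating elements, in time polynomial in $n$ and in the length of the word. Within the same bound one can decide whether $X$ has a rigid conjugate, and find one if it does.
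\end{corollary}

\begin{proof}
Normal forms and slidings can be computed in polynomial time \cite{GG2}. Apply $P(n)\ell^2$ slidings. By Theorem~\ref{T:main} the result lies in $SC(X)$, which is contained in $USS(X)$ \cite{GG1}. If $X$ has a rigid conjugate, then $SC(X)$ consists exactly of the rigid conjugates \cite{GG1}. So it suffices to test the result for rigidity.
\end{proof}

In the program of \cite{BGGM1,BGGM2}, a pseudo-Anosov braid is replaced by a rigid conjugate of a small power. The corollary shows that this step is polynomial in both parameters. It says nothing about the cost of listing the whole ultra summit set, which can be exponentially large in $n$ \cite{prasolov}.

The algorithm above performs a prescribed number of steps, instead of waiting for a repetition. This is necessary.

\begin{example}\label{E:long}
For $r\geq2$, the $3$-braid with normal form $(\sigma_1)^{r-2}(\sigma_1\sigma_2)(\sigma_2\sigma_1)$ is rigid. Cycling rotates its $r$ factors, so its orbit has length $r$. Place such braids side by side, with $r$ running over the first $k$ primes. Cycling acts on each of them separately. We obtain a braid with $n=3k$ and $\ell=O(k\log k)$ whose closed cycling orbit has length at least $2^k$.
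\end{example}

\subsection{The exponent is optimal}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
Let $k\geq4$ and $X=\sigma_3^2\,\sigma_2^2\,\sigma_1^k\,\sigma_4^{k-1}\in B_5$. Consider the infinite word $XXX\cdots$, whose copies of $X$ are numbered from $0$. Order its letters by the transitive closure of the relation `precedes, and has equal or adjacent index'.

Between two successive occurrences of $\sigma_i$, each neighbouring generator occurs either not at all or at least twice. So the relation $\sigma_i\sigma_{i+1}\sigma_i=\sigma_{i+1}\sigma_i\sigma_{i+1}$ never applies to a factor of this word, even after commutations. The positive prefixes of such a factor are therefore its order ideals. An ideal is a simple element if and only if it repeats no generator, since a repetition forces a square.

Give the letters the least possible \emph{levels} $\geq1$ which are non-decreasing for the order, and strictly increasing along the occurrences of each generator. Let $I_m$ be the set of letters of level at most $m$. Let $I_m^+$ be the union of copy $0$ and the shift of $I_m$ by one copy. By induction, $\cy^m(X)$ has infimum $0$ and is spelled by $I_m^+\setminus I_m$, and its initial factor is spelled by $I_{m+1}\setminus I_m$.

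Let $x_i$ and $y_i$ be the levels of the first $\sigma_3$ and the first $\sigma_2$ in copy $i$. Then $x_0=1$, $y_0=2$, and
$$
x_{i+1}=\max(x_i+k-1,\ y_i+1),\qquad y_{i+1}=\max(y_i+k,\ x_{i+1}+1).
$$
The solution is
$$
y_i=ik+2,\qquad x_i=\max\big(i(k-1)+1,\ (i-1)k+3\big).
$$
So $x_{i+1}-x_i$ equals $k-1$ for $i\leq k-3$, and equals $k$ for $i\geq k-2$.

The shift raises every level by at most $k$, and copy $0$ has levels at most $k+2$. Hence $I_m^+\subset I_{m+k}$ for $m\geq2$, with equality for all large $m$. For large $m$ it follows that $\cy^m(X)$ is rigid, of canonical length $k$. Rigid braids lie in their ultra summit sets \cite{BGGM1}. Thus $Y_k=\cy^2(X)$, whose supremum is at most $k$, lies in $SSS(X)$ and has canonical length $k$.

On the closed orbit, any $k$ consecutive conjugating elements have as many letters in total as $X$. So if $m\geq2$ and $\cy^m(X)$ lies on the closed orbit, then $I_{m+k}=I_m^+$. Take $m=x_{k-3}-1=(k-1)(k-3)$. The first $\sigma_3$ of copy $k-2$ has level $m+k$, so it lies in $I_{m+k}$. The first $\sigma_3$ of copy $k-3$ does not lie in $I_m$. Hence $I_{m+k}\neq I_m^+$, and $\cy^m(X)\notin USS(X)$. Since $m-2=k^2-4k+1$, this proves the statement on $Y_k$.

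Finally let $Z_k=Y_k\,\sigma_6^{k+1}\in B_7$. Its initial factor is $\iota(Y_k)\sigma_6$, and its last normal form factor is $\sigma_6$. The element $\iota(Z_k)\wedge\iota(Z_k^{-1})$ is the largest prefix of $\iota(Z_k)$ whose product with this last factor is simple, so it equals $\iota(Y_k)$. Repeating the argument gives $\sli^m(Z_k)=\cy^m(Y_k)\,\sigma_6^{k+1}$ for all $m$. All these braids have canonical length $k+1$, so $Z_k\in SSS(Z_k)$. Moreover $\sli^m(Z_k)$ lies on a closed sliding orbit exactly when $\cy^m(Y_k)$ lies on a closed cycling orbit.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{T:main} uses the geometry of the punctured disc in an essential way. We do not know whether a similar bound holds in the Artin--Tits groups of types $D$, $E$, $F$ and $H$.
\end{remark}

\end{document}
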